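\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\theoremstyle{plain}
\newtheorem*{known}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\fld}{\Bbbk}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\AR}{\mathcal{A}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\DeclareMathOperator{\Cov}{Cov}

\title{$p$-anisotropy and the hardness of recognizing $f$-vectors of simplicial balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that it is NP-hard to decide whether a vector of integers is the $f$-vector of a simplicial ball, in every fixed dimension at least $159$. Hence, unless $\mathrm{P}=\mathrm{NP}$, the problem of Billera and Lee of characterizing these vectors has no answer in the style of the $g$-theorem. The same holds for PL balls and, in large enough dimension, for homology balls over $\FF_p$. The obstruction comes from $p$-anisotropy on the moment curve, and the matching examples come from joins of cyclic polytopes.
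\end{abstract}

\maketitle

\section{Introduction}

Anisotropy says that, in a suitable Artinian reduction of the face ring of a sphere, nonzero elements of low degree have nonzero powers. It was discovered by Papadakis and Petrotou \cite{PP}, and strengthens the biased pairing property of Adiprasito \cite{AHL}. Its best known consequence is the description of the face numbers of spheres.

\begin{known}[\cite{BL1, AHL, APP, PP}]
A vector $(h_0,\dots,h_d)$ of integers is the $h$-vector of a simplicial $(d-1)$-sphere if and only if $h_j=h_{d-j}$ for all $j$ and $(h_0,h_1-h_0,\dots,h_{\lfloor d/2\rfloor}-h_{\lfloor d/2\rfloor-1})$ is the Hilbert function of a standard graded algebra.
\end{known}

By Macaulay's theorem, this criterion is a list of explicit inequalities. It can be tested in time polynomial in the number of digits of the $h_j$.

In 1981, Billera and Lee \cite{BL2} raised the corresponding problem for balls, and conjectured an answer of the same kind. Lee and Schmidt \cite{LS} confirmed it up to dimension four. Kolins \cite{Kol} showed that the conjectured conditions are not sufficient in dimension five and higher, and further necessary conditions were recently found by Grisales G\'omez, Murai and Novik \cite{GMN}. For the larger class of simplicial cell balls there is a complete and simple answer, due to Murai \cite{Mur}. This leaves two questions.

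\begin{enumerate}
\item Do the $f$-vectors of simplicial balls admit a numerical characterization that can be tested efficiently, as those of spheres do?
\item Can one at least complete the list of necessary conditions, so that every vector that does not occur violates a condition that is easy to check?
\end{enumerate}

Our main theorem answers both questions in the negative, under the usual assumptions of complexity theory.

\begin{thm}[Hardness of recognition]\label{thm:main}
Fix a prime $p$ and an integer $d\ge\max(160,6p)$. Consider a class $\mathcal{C}$ of simplicial complexes such that
\begin{itemize}
\item[$(*)$] $\mathcal{C}$ contains all PL $(d-1)$-balls, and all its members are $\FF_p$-homology $(d-1)$-balls.
\end{itemize}
Then it is NP-hard to decide whether a vector of integers, written in binary, is the $f$-vector of a member of $\mathcal{C}$. In particular, this holds for simplicial $(d-1)$-balls whenever $d\ge160$.
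\end{thm}

\begin{rem}
The reduction is a deterministic many-one reduction. A positive answer to the first question, with a polynomial-time test, would therefore give $\mathrm{P}=\mathrm{NP}$. A positive answer to the second, with violations that have certificates verifiable in polynomial time, would give $\mathrm{NP}=\mathrm{coNP}$.
\end{rem}

The proof rests on the $p$-anisotropy theorem of Adiprasito, Hou, Kiyohara, Koizumi and Stephenson \cite{AHKKS}. We use it to obtain an equality of ideals, where it is usually used to obtain inequalities. For certain $h$-vectors, it forces the defining ideal of the Artinian reduction of the ball to be, in low degrees, the intersection of two ideals of known shape. Only their relative position is unknown, and the $h$-vector imposes a quadratic Diophantine condition on it.

The use of extremal Hilbert functions to obstruct balls goes back to the examples in \cite{Kol}. Computational complexity was proposed as a measure for sets of $f$-vectors by Nevo \cite{Nevo}, following the study of their semialgebraicity in \cite{SZ}.

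As an application, we obtain a statement that needs no assumption from complexity theory. Let $e_j$ denote the unit vector of the coordinate $h_j$.

\begin{thm}\label{thm:res}
Let $d\ge160$ and $\beta\ge1$. There are $h\in\ZZ^{d+1}$ and a positive integer $T$ such that, for $1\le\alpha\le\beta$, the vector
\[h-\alpha T\,(e_5+e_{d-5})\]
is the $h$-vector of a simplicial $(d-1)$-ball if and only if $\alpha$ is a square modulo $\beta$.
\end{thm}

\begin{cor}\label{cor:link}
For fixed $d\ge160$, it is NP-hard to decide whether two given vectors are the $f$-vectors of a simplicial $(d-1)$-sphere and of one of its vertex links.
\end{cor}

Section~\ref{sec:prelim} collects background and defines the $h$-vectors that we study. Section~\ref{sec:interior} proves a lemma on the interior ideal of a ball, and uses it to extract a pair of ideals from a ball. Section~\ref{sec:construct} builds a ball from a pair of ideals. Section~\ref{sec:hard} establishes Theorem~\ref{thm:main}, and Section~\ref{sec:app} proves Theorem~\ref{thm:res} and Corollary~\ref{cor:link}. Section~\ref{sec:open} lists what remains open.

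\section{Preliminaries}\label{sec:prelim}

For face rings, $h$-vectors and the theorems of Macaulay and Gotzmann, see \cite[Chapters 4 and 5]{BH}. The $f$-vector and the $h$-vector determine each other linearly, and we work with the latter. We write $I_\varDelta$ for the non-face ideal of a complex $\varDelta$. Throughout, $t$ is a variable and
\[s:=1-t.\]

\subsection{Balls and anisotropy}
An \textbf{$\FF_p$-homology $(d-1)$-ball} is a $(d-1)$-dimensional complex $B$ in which the link of every face $\sigma$, including $\sigma=\emptyset$, either is $\FF_p$-acyclic or has the $\FF_p$-homology of a $(d-1-|\sigma|)$-sphere, and in which the faces with acyclic link form an $\FF_p$-homology $(d-2)$-sphere $\partial B$. Such a complex is Cohen--Macaulay in characteristic $p$, and coning off its boundary with a new vertex $o$ gives an $\FF_p$-homology sphere
\[\varSigma=B\cup(o*\partial B).\]
If $h$ is the $h$-vector of $B$, the Dehn--Sommerville relations for $\varSigma$ and $\partial B$ show that the face ring of $\partial B$ has Hilbert series
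\begin{equation}\label{eq:bd}
s^{-d}\sum_j(h_j-h_{d-j})t^j .
\end{equation}

Let $\fld=\FF_p(\xi_v)$, with one indeterminate for each vertex of $\varSigma$, and let $\theta_i=\sum_v\xi_v^ix_v$ for $1\le i\le d$. For a subcomplex $\varDelta$ of $\varSigma$, put $\AR^*(\varDelta)=\fld[\varDelta]/(\theta_1,\dots,\theta_d)$. Then $\dim\AR^j(B)=h_j$, and $\AR^*(\varSigma)$ is a Poincar\'e duality algebra with top degree $d$.

\begin{thm}[{\cite[Theorem 1.1 and Lemma 4.1]{AHKKS}}]\label{thm:aniso}
If $u\in\AR^j(\varSigma)$ is nonzero and $j\le d/p$, then $u^p\ne0$.
\end{thm}

The proof in \cite{AHKKS} differentiates the degree map with respect to the $\xi_v$. The $p$-th powers of the coefficients of $u$ behave as constants, and what is left is a nonzero derivative of a Vandermonde determinant. For generic parameters, see also \cite{PP, KLS}.

\subsection{$K$-polynomials}
Let $\fa\subset\fld[x_1,\dots,x_n]$ be a squarefree monomial ideal. Its \textbf{$K$-polynomial} $K(\fa)$ is $s^n$ times the Hilbert series of the quotient ring. Choose a random set of variables, each being \emph{present} independently with probability $t$. Then $K(\fa)$ is the probability that no minimal generator of $\fa$ has all its variables present. In particular, $K(\fa)$ does not change when unused variables are added.

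The Alexander dual $\fa^\vee$ is generated by the squarefree monomials that share a variable with every generator of $\fa$. Duality is an involution and reverses inclusions. Passing to the complement of the random set gives
\begin{equation}\label{eq:dual}
K(\fa^\vee)(t)=1-K(\fa)(1-t).
\end{equation}

Suppose now that $x_1,\dots,x_n$ correspond to the vertices of $B$, and set $x_o=0$ in the $\theta_i$. Then $S=\fld[x_1,\dots,x_n]/(\theta_1,\dots,\theta_d)$ is a polynomial ring in $N=n-d$ variables.

\begin{lem}\label{lem:cut}
The Hilbert series of $S/\fa S$ differs from $K(\fa)/s^N$ by a polynomial. The two are equal if the generators of $\fa$ involve at most $N$ variables.
\end{lem}
\begin{proof}
Any $d$ columns of the matrix $(\xi_v^i)$ are independent, so any $N$ variables form a basis of $S_1$. This gives the second statement.

For the first, $K(\fa)/s^N$ is the alternating sum of the Hilbert series of the Koszul homology modules $H_i(\theta;\fld[x]/\fa)$. It suffices to show that these have finite length for $i>0$. The module $\fld[x]/\fa$ has a finite filtration whose factors are shifted polynomial rings on subsets of the variables. On a factor with at least $d$ variables, $\theta$ is a regular sequence. On any other factor, $\theta$ spans all linear forms, so the Koszul homology has finite length.
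\end{proof}

\subsection{Nested ideals}
Call an ideal \textbf{nested} if it arises from the zero ideal by repeating the operations
\[\fn\mapsto(x)+\fn\qquad\text{and}\qquad\fn\mapsto x\,\fn\quad(\fn\neq0),\]
where $x$ is each time a new variable. Duality exchanges the two operations on nonzero ideals, so the dual of a nonzero nested ideal is nested. These ideals are determined by their Hilbert functions. This is essentially contained in the work of Murai--Hibi \cite{MH} and Hoefel--Mermin \cite{HM}; we include a proof of the form we need. We write $\fa_{\langle e\rangle}$ for the ideal generated by the elements of $\fa$ of degree at most $e$.

\begin{lem}\label{lem:nested}
Let $\fn$ be a nested ideal in a polynomial ring $P$, generated in degrees at most $e$, where $e\ge1$.
\begin{enumerate}
\item Let $\fb\subset P$ be a homogeneous ideal generated in degrees at most $e$, with $\dim\fb_e=\dim\fn_e$ and $\dim\fb_{e+1}\le\dim\fn_{e+1}$. Then $\dim\fb_j=\dim\fn_j$ for all $j\ge e$.
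\item Let $\fa\subset P$ be a squarefree monomial ideal with $K(\fa)\equiv K(\fn)\bmod t^{e+2}$. Then $\fa_{\langle e\rangle}$ is obtained from $\fn$ by permuting the variables, and it agrees with $\fa$ in degrees at most $e+1$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $d_1\le\dots\le d_m$ be the degrees of the minimal generators of $\fn$. By induction on the construction, $1-K(\fn)=\sum_it^{d_i}s^{i-1}$. Put $d_0=1$ and $b_i=d_i-d_{i-1}$. The monomials whose first $m$ exponents are lexicographically larger than $(b_1,\dots,b_m)$ span a lexsegment ideal. It is generated by the monomials $x_1^{b_1}\cdots x_i^{b_i}x_i$, of degrees $d_i\le e$, and it has the same Hilbert series as $\fn$. So the Hilbert function of $P/\fn$ attains Macaulay's bound in every step from degree $e$ on. Macaulay's theorem now gives $\dim\fb_{e+1}=\dim\fn_{e+1}$, and Gotzmann's persistence theorem gives the rest.

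(2) By (1), the ideal $\fb=\fa_{\langle e\rangle}$ has $K(\fb)=K(\fn)$. In particular it agrees with $\fa$ up to degree $e+1$. We show, by induction on the construction of $\fn$, that any squarefree monomial ideal $\fb$ with $K(\fb)=K(\fn)$ is a permuted copy of $\fn$. This is clear for $\fn=0$.

Let $\fn=(x)+\fn'$. The linear coefficient of $K(\fb)$ shows that $\fb$ contains a variable $y$. So $\fb=(y)+\fb'$, where $\fb'$ does not involve $y$, and $K(\fb')=K(\fb)/s=K(\fn')$.

Let $\fn=x\fn'$. The height of an ideal is the order of vanishing of its $K$-polynomial at $t=1$, so $\fb$ has height one. So $\fb=y\fb'$, where $\fb'$ does not involve $y$. Since $1-K(\fb)=t(1-K(\fb'))$, we again get $K(\fb')=K(\fn')$.
\end{proof}

\subsection{The test vectors}
Let $r=(r_0,r_1,r_2,r_3)$ be a vector of positive integers. An ideal has \textbf{shape} $r$ if it is of the form
\[I=(R_0)+g_1(R_1)+g_1g_2(R_2)+g_1g_2g_3(R_3),\]
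where the \textbf{layers} $R_i$ are disjoint sets of $r_i$ variables, and the \textbf{gates} $g_1,g_2,g_3$ are three further variables. Such an ideal is nested and generated in degrees at most $4$. Its $K$-polynomial depends only on $r$.

\begin{dfn}
A \textbf{datum} is a tuple $\DD=(r,c,N,\kappa_4,\kappa_5)$ of integers such that, for $0\le i\le3$,
\begin{equation}\label{eq:datum}
r_i\ge c>\kappa_4\ge0\ge\kappa_5,\qquad c\ge4,\qquad N\ge r_0+\dots+r_3+4c+7,\qquad r_ic>2N\kappa_4 .
\end{equation}
Let $K$ and $K'$ be the $K$-polynomials of the shapes $r$ and $(c,c,c,c)$. A \textbf{realization} of $\DD$ is a pair of ideals $I,I'$ of these two shapes, in a common polynomial ring, with
\[K(I+I')\equiv KK'+\kappa_4t^4+\kappa_5t^5\mod t^6 .\]
\end{dfn}

The two ideals may share variables in any way. Together they involve fewer than $N$ variables. Let $G_j$, $X_j$ and $C_j$ be the coefficients of $t^j$ in
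\[K/s^N,\qquad K'/s^N\qquad\text{and}\qquad(KK'+\kappa_4t^4+\kappa_5t^5)/s^N,\]
respectively. For $d\ge160$ we define $h(\DD)=(h_0,\dots,h_d)$ by
\begin{equation}\label{eq:h}
\begin{aligned}
&h_j=G_j+X_j-C_j,\quad h_{d-j}=X_j-C_j&&\text{for }0\le j\le5,\\
&h_j=h_{d-j}=X_{\min(j,7)}&&\text{for }6\le j\le d/2 .
\end{aligned}
\end{equation}
Since $K+K'-KK'\equiv1\bmod t^2$, we have $h_1=N$.

\section{Lemma on the interior ideal}\label{sec:interior}

Let $B$ be an $\FF_p$-homology $(d-1)$-ball. Its \textbf{interior ideal} is the image of $I_{\partial B}$ in $\AR^*(B)=S/I_BS$. The algebra $\AR^*(B)$ may have socle in low degrees, but anisotropy keeps that socle away from the interior ideal. This is a form of biased pairing in the sense of \cite{AHL}.

\begin{lem}\label{lem:interior}
Let $j\le e\le d/p$, and let $u$ be a nonzero element of degree $j$ in the interior ideal. Then $u\cdot\AR^{e-j}(B)\ne0$.
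\end{lem}
\begin{proof}
Represent $u$ by a polynomial in $I_{\partial B}$, and view it in $\AR^*(\varSigma)$. There $x_ou=0$, because the link of $o$ is $\partial B$. Also $u\ne0$, because $\AR^*(B)=\AR^*(\varSigma)/(x_o)$. By Poincar\'e duality there is an element $w$ of degree $e-j$ with $uw\ne0$ in $\AR^e(\varSigma)$.

Suppose that $uw$ vanishes in $\AR^*(B)$. Then $uw=x_ow'$ for some $w'$, and so $(uw)^2=x_ou\cdot ww'=0$. Hence $(uw)^p=0$, which contradicts Theorem~\ref{thm:aniso}.
\end{proof}

\begin{prp}\label{prp:sound}
Let $d\ge\max(160,6p)$. If an $\FF_p$-homology $(d-1)$-ball $B$ has $h$-vector $h(\DD)$, then $\DD$ has a realization.
\end{prp}
\begin{proof}
The ball has $n=N+d$ vertices, so $S$ has $N$ variables. We find the first ideal in the boundary and the second in degrees six and seven, and then compare them.

\emph{The first ideal.} By \eqref{eq:h}, we have $h_j-h_{d-j}=G_j$ for $j\le5$. So \eqref{eq:bd} gives $K(I_{\partial B})\equiv K\bmod t^6$. By Lemma~\ref{lem:nested}(2), the ideal $I=(I_{\partial B})_{\langle4\rangle}$ has shape $r$, and it agrees with $I_{\partial B}$ in degrees at most $5$.

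\emph{The second ideal.} Let $\fb=(I_B)_{\langle6\rangle}$. Then
\[\dim(S/\fb S)_6=h_6=X_6\qquad\text{and}\qquad\dim(S/\fb S)_7\ge h_7=X_7 .\]
Apply Lemma~\ref{lem:nested}(1) in $S$, with $e=6$ and an ideal of shape $(c,c,c,c)$. It gives $\dim(S/\fb S)_j=X_j$ for all $j\ge6$. By Lemma~\ref{lem:cut},
\[K(\fb)\equiv K'\mod s^N .\]
Let $\fn\subset\fld[x_1,\dots,x_n]$ have shape $(c,c,c,c)$. By \eqref{eq:dual}, we have $K(\fb^\vee)\equiv K(\fn^\vee)\bmod t^N$. The ideal $\fn^\vee$ is nested and generated in degrees at most $4c+3\le N-2$. By Lemma~\ref{lem:nested}(2), $\fb^\vee$ contains a permuted copy of $\fn^\vee$. Dualizing, we find an ideal $I'\supset\fb$ of shape $(c,c,c,c)$.

By Lemma~\ref{lem:cut}, $\dim(S/I'S)_6=X_6=h_6$. Therefore the inclusion $(I_BS)_6\subset(I'S)_6$ is an equality:
\begin{equation}\label{eq:six}
(I'S)_6=(I_BS)_6 .
\end{equation}

\emph{The comparison.} We claim that
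\[(I_BS)_j=(IS)_j\cap(I'S)_j\qquad\text{for }j\le5 .\]
The left side is contained in the right, since $I_B\subset I_{\partial B}$ and $\fb\subset I'$. Let $u$ lie in the right side. Its class in $\AR^j(B)$ belongs to the interior ideal, and by \eqref{eq:six} it is annihilated by $\AR^{6-j}(B)$. As $6\le d/p$, Lemma~\ref{lem:interior} shows that this class is zero. This proves the claim.

By the claim and Lemma~\ref{lem:cut}, for $j\le5$ we get
\[\dim\bigl(S/(I+I')S\bigr)_j=G_j+X_j-h_j=C_j .\]
The ideal $I+I'$ involves fewer than $N$ variables, so the left side is the coefficient of $t^j$ in $K(I+I')/s^N$. Hence $I,I'$ is a realization.
\end{proof}

\section{Constructing balls}\label{sec:construct}

We now prove the converse. The building blocks are the facets of cyclic polytopes used by Billera--Lee \cite{BL1} and in the squeezed balls of Kalai \cite{Kal}. One cyclic polytope handles one linear order on the variables. No single order suits both $I$ and $I'$, so we take a join of several.

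\begin{prp}\label{prp:complete}
Let $d\ge160$. If $\DD$ has a realization, then $h(\DD)$ is the $h$-vector of a PL $(d-1)$-ball.
\end{prp}

Take a realization $I,I'$ in exactly $N$ variables, and fix a variable $\ell$ that occurs in neither ideal. We divide the other variables into at most $11$ ordered \textbf{blocks}. Each gate of $I$ or $I'$ is a block by itself. The remaining variables form at most five blocks, according to the layer of $I$ that contains them, if any. Within such a block, list first the variables in no layer of $I'$, and then those in its layers $3,2,1,0$, in this order.

Consider a block $z_1,\dots,z_m$, and put $z_0=1$. A monomial of degree at most $7$ in this block is uniquely $z_{a_1}\cdots z_{a_7}$ with $0\le a_1\le\dots\le a_7$. We associate with it the sets
\[F=\bigcup_{i=1}^7\{2i-1+a_i,\ 2i+a_i\}\qquad\text{and}\qquad\rho=\{2i+a_i: a_i>0\}.\]
By Gale's evenness condition, $F$ is a facet of the cyclic $14$-polytope on $m+14$ vertices.

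Let $\mathcal{M}$ be the set of monomials of degree at most $7$ in the variables other than $\ell$. For $u\in\mathcal{M}$, let $F(u)$ and $\rho(u)$ be the unions of these sets over all blocks, where different blocks use disjoint vertex sets. Thus $|\rho(u)|=\deg u$, and all $F(u)$ have the same size, which is at most $154$. Write $u'\preceq u$ if $a'_i\le a_i$ for all $i$ in every block. This implies $\deg u'\le\deg u$.

\begin{lem}\label{lem:facets}
Let $u,u'\in\mathcal{M}$.
\begin{enumerate}
\item If $\rho(u)\subset F(u')$, then $u\preceq u'$.
\item For $x\in F(u)$, there is at most one $u''\ne u$ with $F(u)-x\subset F(u'')$. If $x\in\rho(u)$, then there is one, and $u''\prec u$.
\item If $u'\preceq u$ and $u'\in I$, then $u\in I$. The same holds for $I'$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1) and (2) we may work in one block.

(1) No two elements of $\rho(u)$ are consecutive, so they lie in different pairs of $F(u')$. If $a_i>0$, then $2i+a_i$ is followed by $7-i$ elements of $\rho(u)$. It therefore lies in one of the first $i$ pairs of $F(u')$, which gives $a_i\le a'_i$.

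(2) A ridge of a polytope lies in two facets. If $x=2i+a_i$ with $a_i>0$, we obtain $u''$ by lowering by one all $a_k$ with $k\le i$ and $a_k=a_i$.

(3) Every gate that divides $u'$ divides $u$. For every other variable $z$ dividing $u'$, the monomial $u$ is divisible by $z$ or by a later variable of the same block. If $z$ lies in a layer of $I$, that variable lies in the same layer. If $z$ lies in a layer of $I'$, that variable lies in the same or a lower layer.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:complete}]
Choose a set $W=\{w_1,w_2,\dots\}$ of new vertices such that $\hat F(u)=F(u)\cup W$ has $d+1$ elements. Then $|W|\ge7$. We first build a ball from $I$, and then modify its interior according to $I'$.

\emph{The initial ball.} Let $\mathcal{G}$ be the set of pairs $(u,i)$ with $u\in\mathcal{M}\setminus I$, $i\ge0$ and $\deg u+i\le5$. Via $(u,i)\mapsto u\ell^i$, these are the monomials of degree at most $5$ outside $I$. By Lemma~\ref{lem:facets}(3), $\mathcal{G}$ is closed downwards in the product order. Put
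\[F(u,i)=\hat F(u)-w_{i+1},\qquad\rho(u,i)=\rho(u)\cup\{w_1,\dots,w_i\},\]
and let $B_0$ be the complex with facets $F(u,i)$ for $(u,i)\in\mathcal{G}$. By Lemma~\ref{lem:facets}(1),
\begin{equation}\label{eq:restr}
\rho(u,i)\subset F(u',i')\quad\Longrightarrow\quad u\preceq u'\ \text{ and }\ i\le i' .
\end{equation}
For $x\in\rho(u,i)$, the set $F(u,i)-x$ lies in a facet with smaller index. This facet is $F(u'',i)$ if $x\in\rho(u)$, and $F(u,k-1)$ if $x=w_k$. So every linear extension of $\mathcal{G}$ is a shelling of $B_0$, with restriction faces $\rho(u,i)$. Hence $B_0$ has $h$-polynomial $\sum_{j\le5}G_jt^j$. By Lemma~\ref{lem:facets}(2), each ridge lies in at most two facets. A shellable complex with this property and with $h_d=0$ is a PL ball \cite{DK}.

\emph{The bistellar moves.} Let $\mathcal{U}=\mathcal{M}\setminus I'$, which is closed downwards under $\preceq$. For $u\in\mathcal{U}$, let $k(u)$ be the least $i\ge0$ with $(u,i)\notin\mathcal{G}$. Put $\hat\rho(u)=\rho(u,k(u))$ and
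\[q(u)=|\hat\rho(u)|=\deg u+k(u).\]
Then $q(u)=6$ if $k(u)>0$, and $q(u)=\deg u$ otherwise. Since $k(1)=6$, we always have $1\le q(u)\le7$.

We run through $\mathcal{U}$ in a linear extension of $\preceq$. At the step $u$, we remove the facets $\hat F(u)-x$ with $x\in\hat\rho(u)$, and we add those with $x\notin\hat\rho(u)$. Assume that the earlier steps were bistellar moves. We check two facts about the current ball.

First, $\hat\rho(u)$ is not a face. It lies in no facet of $B_0$, by \eqref{eq:restr} and because $(u,k(u))\notin\mathcal{G}$. It lies in no earlier $\hat F(u')$, by Lemma~\ref{lem:facets}(1).

Second, $\hat F(u)-x$ is a facet for every $x\in\hat\rho(u)$. If $x=w_i$, this set is the facet $F(u,i-1)$ of $B_0$. It lies in no other $\hat F(u')$, so it has not been removed. If $x\in\rho(u)$, this set contains $W$, so it is not a facet of $B_0$. It lies in exactly one other $\hat F(u'')$, and $u''\prec u$. It was therefore absent before the step $u''$, was added at that step, and has not been touched since.

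The link of $\hat F(u)\setminus\hat\rho(u)$ is a ball or a sphere. By the second fact it contains the boundary of the simplex $\hat\rho(u)$, which has the same dimension, so the two are equal. By the first fact, the step is then a bistellar move, and its result is again a PL ball.

\emph{The $h$-vector.} A bistellar move whose new minimal face has $q$ vertices adds $(t^q-t^{d+1-q})/s$ to the $h$-polynomial. So the final ball has $h$-polynomial
\[\sum_{j\le5}G_jt^j+\sum_{u\in\mathcal{U}}\bigl(t^{q(u)}+\dots+t^{d-q(u)}\bigr).\]
Let $j\le7$. The map $u\mapsto u\ell^{j-\deg u}$ identifies $\{u\in\mathcal{U}:q(u)\le j\}$ with the set of monomials of degree $j$ that lie outside $I'$ and do not come from $\mathcal{G}$. There are $X_j-C_j$ of these for $j\le5$, since $I,I'$ is a realization, and $X_j$ for $j=6,7$. This gives \eqref{eq:h}.
\end{proof}

\section{Establishing hardness}\label{sec:hard}

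By Propositions~\ref{prp:sound} and~\ref{prp:complete}, it remains to show that it is NP-hard to decide whether a datum has a realization.

Let $I,I'$ have the shapes prescribed by $\DD$, with layers $R_i,R'_j$ and gates $g_i,g'_j$. Let $E$ be the event that all variables of some minimal generator of $I$ are present, and define $E'$ likewise. Then
\[K(I+I')-KK'=\Cov(E,E').\]
We say that $g_i$ and the elements of $R_i$ have \textbf{level} $i$ in $I$, and similarly for $I'$. The first lemma restricts the common variables. Its proof is the martingale proof of the inequality of Harris \cite{Har}.

\begin{lem}\label{lem:common}
Let $I,I'$ be a realization of $\DD$, and let $z$ have level $i$ in $I$ and level $j$ in $I'$. Then $i+j\ge3$. If $i+j=3$, then $z$ is a gate of neither ideal. If $i+j=4$, then $z$ is not a gate of both.
\end{lem}
\begin{proof}
List the variables that occur as $z=z_1,z_2,\dots,z_m$, where $m<N$, and reveal them in this order. Call $z_k$ pivotal for $E$ if changing its state changes whether $E$ occurs. Let $\pi_k$ be the probability of this, conditional on the states of $z_1,\dots,z_{k-1}$, and define $\pi'_k$ likewise.

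The event $E$ is increasing. So revealing $z_k$ changes its conditional probability by $(\omega_k-t)\pi_k$, where $\omega_k\in\{0,1\}$ is the state of $z_k$. Increments at different times are uncorrelated, and therefore
\[\Cov(E,E')=ts\sum_k\mathbb{E}[\pi_k\pi'_k]=ts\,\pi_1\pi'_1+\varXi .\]
Here $\varXi$ is a sum of terms $t^as^b$ with $b\le2N$, each with coefficient one and with repetitions allowed.

The lowest term of $\pi_1$ is $wt^i$, where $w=r_i$ if $z=g_i$ and $w=1$ if $z\in R_i$. Likewise the lowest term of $\pi'_1$ is $w't^j$, where $w'=c$ or $w'=1$. So the lowest term of $ts\,\pi_1\pi'_1$ is $ww't^{i+j+1}$. Lowest terms are positive and cannot cancel. Since the total is $\kappa_4t^4+\kappa_5t^5+\cdots$, we get $i+j\ge3$, and all terms of $\varXi$ have $a\ge4$.

If $i+j=3$, then $ww'\le\kappa_4$, and \eqref{eq:datum} forces $w=w'=1$. If $i+j=4$, then exactly $\kappa_4$ terms of $\varXi$ have $a=4$. Hence $0\ge\kappa_5\ge ww'-2N\kappa_4$, and \eqref{eq:datum} excludes $ww'=r_ic$.
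\end{proof}

Put $v_i=r_0+\dots+r_i$ and $M_i=v_i+(4-i)c$. For $Y=(Y_0,\dots,Y_3)\in\ZZ^4$, define
\[\varTheta(Y)=\sum_{i=0}^3\Bigl(\frac{Y_i(Y_i+1)}2-M_iY_i\Bigr).\]

\begin{lem}\label{lem:quad}
Let $\DD$ be a datum.
\begin{enumerate}
\item If $\DD$ has a realization, then there is $Y\in\ZZ^4$ with all $Y_i\ge-6$, with $\sum Y_i=\kappa_4$, and with $|\kappa_5-\varTheta(Y)|\le100c$.
\item If there is $Y\in\ZZ^4$ with all $Y_i\ge0$, with $\sum Y_i=\kappa_4$, and with $0\le\kappa_5-\varTheta(Y)\le c-\kappa_4$, then $\DD$ has a realization.
\end{enumerate}
\end{lem}
\begin{proof}
We first compute $\Cov(E,E')$ modulo $t^6$ for any pair $I,I'$ that satisfies the conclusion of Lemma~\ref{lem:common}. Let $E_i$ be the event that $g_1,\dots,g_i$ are present, no variable of $R_0\cup\dots\cup R_{i-1}$ is present, and some variable of $R_i$ is present. Then $E$ is the disjoint union of $E_0,\dots,E_3$. With the same notation for $I'$,
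\[\Cov(E,E')=\sum_{i,j}\Cov(E_i,E'_j).\]
The event $E_i$ depends only on variables of level at most $i$. So the terms with $i+j\le2$ vanish.

Let $i+j=3$. The only variables shared by $E_i$ and $E'_j$ are those of $R_i\cap R'_j$. If there are $y_i$ of them, then $0\le y_i\le c$ and
\[\Cov(E_i,E'_j)=t^3\bigl(s^{M_i-y_i}-s^{M_i}\bigr)\equiv y_it^4+\Bigl(\frac{y_i(y_i+1)}2-M_iy_i\Bigr)t^5 .\]
These four terms add up to $(\sum y_i)t^4+\varTheta(y)t^5$.

Let $i+j\ge4$. There are six such pairs. The product of the probabilities of $E_i$ and $E'_j$ is divisible by $t^6$, so only the probability of $E_i\cap E'_j$ matters. This event requires the variables of
\[P=\{g_1,\dots,g_i,g'_1,\dots,g'_j\}\]
to be present, and those of
\[Q=R_0\cup\dots\cup R_{i-1}\cup R'_0\cup\dots\cup R'_{j-1}\]
to be absent. Since $g_a\ne g'_b$ whenever $a+b\le4$, we have $|P|\ge4$. If $P$ meets $Q$, the probability is zero. If $|P|\ge5$, it is congruent to $0$ or $t^5$. Otherwise it is congruent to
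\[
\begin{cases}
t^4-|Q|\,t^5&\text{if $P$ meets both $R_i$ and $R'_j$,}\\
|R_i\setminus Q|\,t^5&\text{if $P$ meets $R'_j$ but not $R_i$,}\\
|R'_j\setminus Q|\,t^5&\text{if $P$ meets $R_i$ but not $R'_j$,}\\
|(R_i\cap R'_j)\setminus Q|\,t^5&\text{if $P$ meets neither.}
\end{cases}
\]

(1) Put $T_k=t^4-v_kt^5$. The number $|Q|$ is within $3c$ of $v_{i-1}$, and $|R_i\setminus Q|$ is within $3c$ of $r_i$. So each of the six terms is congruent to one of $T_{i-1}$, $T_{i-1}-T_i$ and $0$, plus an error $\varepsilon t^5$ with $|\varepsilon|\le3c$. Their sum is thus $\sum_k\eta_kT_k+\varepsilon t^5$, with integers $\eta_k$ satisfying $|\eta_k|\le6$ and $\sum|\eta_k|\le12$, and with $|\varepsilon|\le18c$.

Let $Y=y+\eta$. Then $Y_k\ge-6$ and $\sum Y_k=\kappa_4$. Moreover $\kappa_5=\varTheta(y)-\sum\eta_kv_k+\varepsilon$, so
\[\kappa_5-\varTheta(Y)=\sum_k\eta_k\Bigl(M_k-v_k-y_k-\frac{\eta_k+1}2\Bigr)+\varepsilon .\]
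Each bracket has absolute value at most $6c$. The total is therefore at most $90c$ in absolute value.

(2) Let $q=\kappa_5-\varTheta(Y)$. Choose layers with $|R_i\cap R'_{3-i}|=Y_i$ and $|R_2\cap R'_2|=q$, and with all other intersections empty. This is possible since $q+\kappa_4\le c\le r_i$. Take six further variables as gates. This pair satisfies the conclusion of Lemma~\ref{lem:common}. The set $P$ has $i+j$ elements and meets no layer, so the terms with $i+j\ge4$ add up to $qt^5$. Hence $\Cov(E,E')\equiv\kappa_4t^4+\kappa_5t^5$.
\end{proof}

We reduce from the following problem.

\begin{thm}[Manders--Adleman \cite{MA}]\label{thm:MA}
Given positive integers $\alpha,\beta,\gamma$ in binary, it is NP-complete to decide whether there is an integer $x$ with $0\le x\le\gamma$ and $x^2\equiv\alpha\pmod\beta$.
\end{thm}

Lemma~\ref{lem:quad} controls $\varTheta$ only up to an error of order $c$, so we scale the congruence until this error is harmless. Let $\varLambda$ be an integer with $\varLambda\ge\max(\alpha,\beta,\gamma)$, and put
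\begin{gather*}
L=10^9\varLambda^4,\qquad c=L^2/1000,\qquad N=10L^5,\\
m=(0,\ L,\ 2L+1,\ 3L),\qquad Y^\circ=(L,\ (2L+1)\gamma+L,\ 0,\ L).
\end{gather*}
We define $r$ by prescribing the numbers $M_i=v_i+(4-i)c$ to be
\[M_i=L^4(L+m_i)+Y_i^\circ\quad(i=0,1,2),\qquad M_3=L^4(L+m_3)+Y^\circ_3+3L^2\beta .\]
Finally, put
\[\kappa_4=\sum_iY_i^\circ,\qquad\kappa_5=\varTheta(Y^\circ)+3L^2\alpha+c/2 .\]
Then $L^5/2\le r_i\le2L^5$ and $3L\le\kappa_4\le6L\varLambda\le c/10^5$. Also $\varTheta(Y^\circ)\le\kappa_4^2-L^5\kappa_4$, so that $\kappa_5<0$. Thus \eqref{eq:datum} holds, and we have defined a datum $\DD$.

\begin{prp}\label{prp:red}
This datum has a realization if and only if $x^2\equiv\alpha\pmod\beta$ for some integer $x$ with $0\le x\le\gamma$.
\end{prp}
\begin{proof}
If $Z\in\ZZ^4$ has coordinate sum zero, then
\begin{equation}\label{eq:theta}
\varTheta(Y^\circ+Z)-\kappa_5=\tfrac12|Z|^2-L^4\langle m,Z\rangle-3L^2(\beta Z_3+\alpha)-c/2 .
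\end{equation}
The equation $\langle m,Z\rangle=0$ forces $L\mid Z_2$. So the integer solutions of $\sum Z_i=\langle m,Z\rangle=0$ are exactly the vectors
\[Z(x,y)=x\,(L+1,\,-2L-1,\,L,\,0)+y\,(2,\,-3,\,0,\,1),\qquad x,y\in\ZZ .\]
For these we have
\begin{equation}\label{eq:Y}
Y^\circ+Z(x,y)=\bigl(L+(L+1)x+2y,\ \ (2L+1)(\gamma-x)+L-3y,\ \ Lx,\ \ L+y\bigr),
\end{equation}
and \eqref{eq:theta} becomes
\begin{equation}\label{eq:final}
\varTheta\bigl(Y^\circ+Z(x,y)\bigr)-\kappa_5=3L^2(x^2-\beta y-\alpha)+\delta-c/2,
\end{equation}
where $\delta=(3L+1)x^2+(8L+5)xy+7y^2$. If $|x|\le12\varLambda$ and $|y|\le100\varLambda^2$, then $|\delta|\le10^5L\varLambda^4=c/10$.

Suppose that $x^2=\alpha+\beta y$ with $0\le x\le\gamma$. Then $|y|\le\varLambda^2$, so the vector $Y$ in \eqref{eq:Y} is nonnegative. By \eqref{eq:final}, $\kappa_5-\varTheta(Y)$ lies between $0.4c$ and $0.6c$. Lemma~\ref{lem:quad}(2) gives a realization.

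Conversely, suppose there is a realization. Take $Y$ from Lemma~\ref{lem:quad}(1), and put $Z=Y-Y^\circ$. Then $\sum Z_i=0$ and $|Z_i|\le\kappa_4+18\le12L\varLambda$. In particular $\frac12|Z|^2\le288L^2\varLambda^2$. The left side of \eqref{eq:theta} is at most $100c$ in absolute value, and $101c<L^2$. Therefore
\[L^4|\langle m,Z\rangle|\le288L^2\varLambda^2+36L^3\varLambda^2+3L^2\varLambda+L^2<L^4 .\]
So $\langle m,Z\rangle=0$, and $Z=Z(x,y)$ with $|x|\le12\varLambda$. Using \eqref{eq:theta} again, we get
\[3L^2\beta|y|\le288L^2\varLambda^2+3L^2\varLambda+L^2,\]
so $|y|\le100\varLambda^2$. Now \eqref{eq:final} gives $3L^2|x^2-\beta y-\alpha|\le101c<L^2$, and hence $x^2=\alpha+\beta y$. Finally, all entries of \eqref{eq:Y} are at least $-6$. The entry $Lx$ gives $x\ge0$, and the entry before it gives $x\le\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given $\alpha,\beta,\gamma$, take $\varLambda=\max(\alpha,\beta,\gamma)$ and form $\DD$. The entries of $\DD$ have $O(1+\log\varLambda)$ digits. Those of $h(\DD)$ are fixed polynomials in the entries of $\DD$, since only coefficients of $t^j$ with $j\le7$ are needed. So $h(\DD)$ and the corresponding $f$-vector can be computed in polynomial time.

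If the congruence has a solution with $0\le x\le\gamma$, then $h(\DD)$ is the $h$-vector of a PL ball, by Propositions~\ref{prp:red} and~\ref{prp:complete}. If it has none, then $h(\DD)$ is not the $h$-vector of any $\FF_p$-homology ball, by Propositions~\ref{prp:red} and~\ref{prp:sound}. Condition $(*)$ and Theorem~\ref{thm:MA} finish the proof. For simplicial balls, take $p=2$.
\end{proof}

\section{Application to quadratic residues and vertex links}\label{sec:app}

\begin{proof}[Proof of Theorem~\ref{thm:res}]
Form the datum of Section~\ref{sec:hard} with $\gamma=\varLambda=\beta$, and let $\alpha$ run from $1$ to $\beta$. Only $\kappa_5$ depends on $\alpha$, and it grows by $T=3L^2$ at each step. Among the numbers used in \eqref{eq:h}, this changes only $C_5$, which also grows by $T$. So $h(\DD)=h-\alpha T(e_5+e_{d-5})$ for a fixed vector $h$. Now apply Propositions~\ref{prp:sound}, \ref{prp:complete} and~\ref{prp:red}, with $p=2$.
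\end{proof}

\begin{rem}
Spheres behave differently. By the $g$-theorem, the $h$-vectors of spheres on a line in the direction $e_5+e_{d-5}$ form an interval of lattice points, because each of the defining inequalities is monotone along that line.
\end{rem}

\begin{proof}[Proof of Corollary~\ref{cor:link}]
By \eqref{eq:bd}, the $f$-vectors of $\varSigma$ and $\partial B$ are linear functions of the $h$-vector of $B$. Apply these functions to $h(\DD)$. If $h(\DD)$ belongs to a PL ball, the resulting pair belongs to a PL sphere and a vertex link. Conversely, suppose that the pair belongs to a simplicial sphere and a vertex link. Deleting the vertex leaves an $\FF_2$-homology ball with $h$-vector $h(\DD)$. So the reduction of Theorem~\ref{thm:main} applies.
\end{proof}

\section{Open problems}\label{sec:open}

Recognition takes polynomial time up to dimension four \cite{LS}, and it is NP-hard from dimension $159$ on. Our results say nothing about the dimensions in between. In particular they do not decide the conjecture of Kolins on $5$-balls \cite{Kol}. The constant comes entirely from Section~\ref{sec:construct}, since for $p=2$ the argument of Section~\ref{sec:interior} needs only $d\ge14$. We also do not know whether the recognition problem lies in NP, as a ball is exponentially larger than its $f$-vector.

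Billera and Lee were motivated by unbounded simple polyhedra, which correspond to regular triangulations. The obstruction applies to these, but we have not shown that the balls of Section~\ref{sec:construct} are regular.

\begin{conj}
In every sufficiently large fixed dimension, it is NP-hard to recognize the $f$-vectors of regular triangulations of point configurations.
\end{conj}

Finally, Lemma~\ref{lem:interior} needs a prime that is small compared with $d$. It is therefore open whether Theorem~\ref{thm:main} extends to rational homology balls.

\end{document}
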